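\documentclass{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Ex}[Theorem]{Example}
\newtheorem{Que}[Theorem]{Question}
\newtheorem*{Que*}{Question}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\frk}{frk}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\RInd}{RInd}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Fr}{\mathrm{Fr}^*}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\m}{\mathfrak{m}}
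\newcommand{\n}{\mathfrak{n}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\one}{\mathbf{1}}

\title{The limit F-signature of reductive quotient singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the F-signatures of the reductions modulo $p$ of an invariant ring $\Sym(V)^G$ converge to a rational number as $p\to\infty$, for every reductive group $G$ and every representation $V$ in characteristic zero. The same holds for Hilbert--Kunz multiplicities. For connected $G$ and large $p$, the free rank of the Frobenius pushforward is a fixed integer combination of multiplicities in the symmetric powers of $V$, computed in characteristic zero.
\end{abstract}

\maketitle

\section*{Introduction}

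Let $R$ be an F-finite local domain of characteristic $p$ and dimension $d$ with perfect residue field. Write $F^e_*R$ for its $e$-th Frobenius pushforward, and $\frk$ for the maximal rank of a free direct summand. The \emph{F-signature} \cite{HL02,Tuc12} and the \emph{Hilbert--Kunz multiplicity} of an ideal $I$ of finite colength are
\[
s(R)=\lim_{e\to\infty}\frac{\frk F^e_*R}{p^{ed}},\qquad
e_{\mathrm{HK}}(I)=\lim_{e\to\infty}\frac{\ell(R/I^{[p^e]})}{p^{ed}}.
\]
Brenner and Caminata \cite{BC16} look for a counterpart of the F-signature in characteristic zero. Their point of departure is the following problem.

\begin{Que*}
Let $R$ be a singularity in characteristic zero with reductions $R_p$. Does $s(R_p)$ converge as $p\to\infty$, and can the limit be described in characteristic zero?
\end{Que*}

Frobenius maps in different characteristics have no evident relation, so they propose to use symmetric powers instead. For a Kleinian singularity $k[[u,v]]^G$ their symmetric signature counts invariants in the symmetric powers of the defining representation. It equals $1/|G|$, which is also the F-signature \cite{WY04}. This agreement fails for groups of positive dimension: the differential symmetric signature of the torus quotient $xy=zw$ is $0$ \cite{BC17}, while its F-signature is $2/3$.

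Lower bounds for $s(R_p)$ are now well understood. Takagi and Yamaguchi \cite{TY25} proved $\liminf s(R_p)>0$ for reductive quotient singularities, and this has been extended to all klt singularities \cite{AA26,LP26}. Convergence is known in special families, where it comes from explicit calculation. These include toric rings \cite{Sin05}, diagonal hypersurfaces \cite{GM10,CSTZ24} and simple singularities \cite{CR26}. Among invariant rings of non-abelian connected groups, determinantal rings are studied in \cite{HMPT26}, and Lyle \cite{Lyl26} determines the limit for Grassmannians of two-planes. Raedschelders, \v Spenko and Van den Bergh \cite{RSV19} had described the Frobenius summands of the latter rings.

We answer the question for all reductive quotient singularities.

\begin{ThmA}
Let $G$ be a reductive group over $\overline{\QQ}$, not necessarily connected, and let $V$ be a finite-dimensional representation. Let $R=\Sym(V)^G$, with irrelevant ideal $\m$, and let $I$ be an $\m$-primary ideal. There are rational numbers $s_\infty(R)$ and $e_\infty(I)$ such that
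\[
s(R_p)=s_\infty(R)+O(1/p),\qquad e_{\mathrm{HK}}(I_p)=e_\infty(I)+O(1/p).
\]
\end{ThmA}

Here $R_p$ is the reduction of a model of $R$ at any prime of residue characteristic $p$. By \cite{TY25} the number $s_\infty(R)$ is positive. The theorem applies for example to the invariants of forms of any degree in any number of variables, of tuples of matrices, and of tensors. It also gives the limit F-signature at every point of a reductive quotient of a smooth variety (Corollary \ref{cor:luna}), such as a moduli space of quiver representations or of semistable bundles on a curve.

Our second result shows that symmetric powers do govern the F-signature of these rings, as in the Kleinian case, provided one counts other isotypic components along with the invariants. Let $[Z:\lambda]$ be the multiplicity, in characteristic zero, of the irreducible representation of highest weight $\lambda$ in $Z$.

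\begin{ThmB}
Assume moreover that $G$ is connected. There are finitely many integers $c_i$ and $j_i\geq 0$ and weights $\alpha_i,\beta_i$ such that for all large $p$
\[
\frk F_*R_p=\sum_i c_i\sum_{n=j_ip}^{(j_i+1)p-1}\big[\Sym^nV:p\alpha_i+\beta_i\big].
\]
A formula of the same shape holds for $\ell(R_p/I_p^{[p]})$.
\end{ThmB}

We do not settle the question for arbitrary singularities, and our bound on $p$ is not effective.

The main idea is to regard $\Sym(V)$ in characteristic $p$ as a module over its own de Rham complex. This module is rigid in a strong sense: it is a tilting object. Its direct summands, and with them the number of free summands of $F_*R_p$, are therefore determined by its character. The category in which this takes place is then shown to be independent of $p$ in any bounded range.

The ingredients are Ringel's construction of tilting objects \cite{Rin91}, the symmetrization argument of Deligne and Illusie \cite{DI87}, and the induction theorem of Arkhipov, Bezrukavnikov and Ginzburg \cite{ABG04} in its modular form \cite{HKS16,AR18}. The strategy is modelled on the proofs that modular representation theory stabilizes for large $p$ \cite{AJS94,BM13}.

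Section \ref{sec:red} reduces the problem to finitely many graded pieces of the first Frobenius pushforward. Section \ref{sec:tilt} develops the tilting theory in a fixed characteristic, and Section \ref{sec:ind} compares different characteristics. Theorems A and B are proved in Section \ref{sec:main}.

\section{F-signature and reduction modulo $p$}\label{sec:red}

\subsection{The setting}\label{sub:setting}
Let $G$ be a split connected reductive group over $\ZZ$. A \emph{lattice} is a representation on a free $\ZZ$-module of finite rank. We fix a $G$-lattice $V$ and put $S=\Sym(V)$ and $R'=S^G$. For a $G$-lattice $M$, let $\Cov(M)=(S\otimes M)^G$ be the module of covariants. By \cite{Ses77}, $R'$ is a finitely generated ring and $\Cov(M)$ is a finite $R'$-module.

To treat disconnected groups later we also allow subrings. Let $\oo$ be the ring of integers of a number field with finitely many primes inverted. We fix a finitely generated graded $\oo$-subalgebra $R\subseteq R'\otimes\oo$ over which $R'\otimes \oo$ is finite, of relative dimension $d\geq1$. We also fix an ideal $I\subseteq\m=R_+$ which contains a power of $\m$. Further primes of $\oo$ are inverted whenever convenient.

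For a maximal ideal of $\oo$, we write $p$ for the residue characteristic and $k$ for an algebraic closure of the residue field. A subscript $p$ denotes base change to $k$, and is dropped when no confusion can arise. In particular, ``for large $p$'' means ``for all but finitely many maximal ideals of $\oo$''. We write $D^nV=(\Sym^nV^*)^*$ for the divided powers.

\begin{Lemma}\label{lem:good}
Let $M$ be a $G$-lattice. For large $p$ and all $n$, the module $\Sym^nV_p\otimes M_p$ has a good filtration and $D^nV_p\otimes M_p$ has a Weyl filtration. Moreover $\Cov(M)_p=(S_p\otimes M_p)^G$.
\end{Lemma}

\begin{proof}
This is standard, compare \cite{AJ84}. For large $p$, the modules $M_p$ and $\bigwedge^iV_p$ and their duals are sums of simple Weyl modules. Modules with a good filtration are closed under tensor products and cokernels of injections \cite[II.4]{Jan03}. The Koszul complex resolves $\Sym^nV$ by the modules $\bigwedge^iV\otimes\Sym^{n-i}V$ with $i\geq1$. So the first claim follows by induction on $n$, and the second by duality. The invariants of a lattice form a saturated sublattice, and the dimension of the invariants of a module with a good filtration depends only on its character. This gives the last claim.
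\end{proof}

\subsection{Passing to the first Frobenius power}
From now on $\phi$ is one of the following two additive functions on finite $R_p$-modules, localized at $\m$:
\[
\phi(N)=\frk N\qquad\text{or}\qquad\phi(N)=\ell(N/IN).
\]
Put $\phi^\infty(R_p)=\lim_e\phi(F^e_*R_p)/p^{ed}$. This is $s(R_p)$ in the first case and $e_{\mathrm{HK}}(I_p)$ in the second. Estimates of the next kind go back to \cite{Tuc12,PT18,Smi20}.

\begin{Lemma}\label{lem:uniform}
Let $N$ be a finite graded $R$-module of rank $r$. Then
\[
\phi(F_*N_p)=r\,\phi(F_*R_p)+O(p^{d-1}),\qquad \phi(F_*R_p)=\phi^\infty(R_p)\,p^d+O(p^{d-1}),
\]
and $\phi(F_*R_p)=O(p^d)$.
\end{Lemma}

\begin{proof}
Let $q=p^e$ and $\phi_q(L)=\phi(F^e_*L)$. This number is the colength of a submodule of $L$ which is functorial in $L$ and contains $I^{[q]}L$. The submodule is either $I^{[q]}L$ itself, or the set of elements sent into $\m$ by every map $F^e_*L\to R_p$.

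Fix a nonzero homogeneous $c\in\m$. The ring $R/(c)$ is finite over a polynomial ring on $d-1$ elements of $I$. Hence $\ell(R_p/(c,I^{[q]}))\leq Cq^{d-1}$, with $C$ independent of $p$ and $q$. So if a map $L\to L'$ has a cokernel with $g$ generators which is killed by $c$, then
\begin{equation}\label{eq:approx}
\phi_q(L')\leq\phi_q(L)+Cg\,q^{d-1}.
\end{equation}
There are maps $R^r\to N$ and $N\to R^r$ whose cokernels are killed by some such $c$. This gives the first estimate.

Let $P\subseteq R$ be a graded Noether normalization. Let $c\in\m$ be a nonzero multiple of the discriminant of a homogeneous basis of the fraction field extension, chosen inside $R$. For large $p$ the trace form gives
\[
c\,R_p^{1/p}\subseteq P_p^{1/p}\otimes_{P_p}R_p\subseteq R_p^{1/p}.
\]
The middle module is free of rank $p^d$ over $R_p$, and $R_p^{1/p}$ has $O(p^d)$ generators. By \eqref{eq:approx} we get $|\phi_{pq}(R_p)-p^d\phi_q(R_p)|\leq C'p^dq^{d-1}$. Dividing by $(pq)^d$ and summing over $q=p,p^2,\dots$ proves the second estimate. The last one follows from $\phi(F_*R_p)\leq\ell(R_p/I^{[p]})$.
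\end{proof}

The module $\Cov(M)_p$ is defined over $\mathbb F_p$. Therefore its Frobenius pushforward is isomorphic to
\begin{equation}\label{eq:push}
\bigoplus_{m=0}^{p-1}\ \bigoplus_{j\geq0}\ (\Sym^{m+jp}V_p\otimes M_p)^G,
\end{equation}
where $f(x)\in R'_p$ acts by multiplication with $f(x^p)$, and $x$ is a basis of $V$. We grade it by $j$.

Let $J\geq0$, and let $N$ be a finite graded $R_p$-module concentrated in degrees $0,\dots,J$. If $\phi$ is the length function, put $\phi_J(N)=\ell(N/IN)$. If $\phi$ is the free rank, let $\phi_J(N)$ be the sum, over $j\leq J$, of the ranks of the evaluation pairings
\[
N_j\times\Hom\big(N,R_p(-j)_{\leq J}\big)_0\longrightarrow k .
\]
Here the subscript $\leq J$ denotes the quotient by all degrees greater than $J$. In both cases $\phi_J$ is additive on direct sums, and it is computed by linear algebra.

\begin{Lemma}\label{lem:trunc}
There is an integer $J$ such that, for every $G$-lattice $M$ and all $p$ which are large in terms of $M$, we have $\phi(F_*\Cov(M)_p)=\phi_J\big((F_*\Cov(M)_p)_{\leq J}\big)$.
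\end{Lemma}

\begin{proof}
Let $P$ be as above, with generators of degrees $\delta_1,\dots,\delta_d$. A presentation of $\Cov(M)$ over $P$ involves only degrees less than $p$, once $p$ is large. Hence $L=F_*\Cov(M)_p$ has a presentation over $P_p$ in degrees at most $1+\sum\delta_i$. To present $L$ over $R_p$ it suffices to add relations describing the action of the algebra generators of $R$ on the generators of $L$. So $L$ is presented over $R_p$ in degrees at most some $J_0$, which is independent of $M$ and $p$.

For $J\geq J_0$ the graded maps $L\to R_p(-j)$ are the same as the graded maps between the truncations. This settles the case of the free rank. If $R_{\geq b}\subseteq I$, then $L_{\geq J_0+b}\subseteq IL$. So $J=J_0+b$ works in both cases.
\end{proof}

We fix this $J$ for the rest of the paper.

\section{Symmetric powers and the de Rham complex}\label{sec:tilt}

In this section $p$ is fixed and large, and all groups are over $k$. We write $D^b(H)$ for the bounded derived category of finite-dimensional representations of $H$. We regard it as a stable symmetric monoidal $\infty$-category \cite{Lur17}, so that we can speak of algebras and modules in it. The symbol $\Hom$ refers to the homotopy category.

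\subsection{The principal block}
Let $B$ be a Borel subgroup corresponding to the negative roots, and let $\n$ be the Lie algebra of its unipotent radical. Let $X$ be the weight lattice, $W$ the Weyl group, and $\rho$ the half sum of the positive roots. Pullback along the Frobenius endomorphism is denoted by $\Fr$.

For $\chi\in X$, let $w_\chi\in W$ be the shortest element such that $w_\chi\chi$ is dominant, and put
\[
\lambda_\chi=\lambda_\chi(p)=p\,w_\chi\chi+w_\chi\rho-\rho .
\]
The map $\chi\mapsto\lambda_\chi$ is a bijection from $X$ to the set of dominant weights in $W\cdot pX$, where the dot is the usual shifted action. We write $\psi\leq\chi$ if $\lambda_\psi\leq\lambda_\chi$ in the dominance order. Expanding in simple roots shows that this order on $X$ is the same for all large $p$. Each $\chi$ has only finitely many predecessors. We fix a linear refinement of this order.

Let $\cD_p\subseteq D^b(G)$ consist of the complexes whose cohomology has only composition factors $L(\lambda_\chi)$. By the linkage principle $\cD_p$ is a direct factor of $D^b(G)$. By Steinberg's theorem, both $\cD_p$ and its complement are stable under tensoring with Frobenius twists.

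Let $\Delta_\chi$ be the Weyl module of highest weight $\lambda_\chi$. We have $\Ext^*(\Delta_\chi,\Delta_\chi)=k$. Moreover $\Ext^*(\Delta_\psi,L(\lambda_\chi))$ and $\Ext^*(\Delta_\psi,\Delta_\chi)$ vanish unless $\psi\leq\chi$ \cite[II.4, II.6]{Jan03}.

\begin{Theorem}[Induction theorem, \cite{ABG04,HKS16,AR18}]\label{thm:induction}
Let $\cP_p\subseteq D^b(B)$ be the triangulated subcategory generated by the characters $p\chi$, $\chi\in X$. For large $p$, the functor $\RInd_B^G\colon\cP_p\to\cD_p$ is an equivalence.
\end{Theorem}

In \cite{AR18} this is proved for $p$ greater than the Coxeter number, when the derived group is simply connected. The general case follows by passing to a finite central cover and decomposing according to the characters of its kernel.

\begin{Lemma}\label{lem:mutation}
Start with $Z=\RInd_B^G(p\chi)[\ell(w_\chi)]$. For each $\psi<\chi$, in increasing order, replace $Z$ by the fibre of the coevaluation map
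\[
Z\longrightarrow\bigoplus_n\Hom(Z,\Delta_\psi[n])^*\otimes\Delta_\psi[n].
\]
The result is isomorphic to $\Delta_\chi$.
\end{Lemma}

\begin{proof}
Let $\cD_{<\chi}$ be the subcategory generated by the $\Delta_\psi$ with $\psi<\chi$. By strong linkage \cite[II.6.13--16]{Jan03}, the initial object becomes isomorphic to $L(\lambda_\chi)$, and hence to $\Delta_\chi$, in the quotient $\cD_p/\cD_{<\chi}$. The steps do not change its image in this quotient. Both the final object and $\Delta_\chi$ are left orthogonal to $\cD_{<\chi}$, and the left orthogonal embeds fully faithfully in the quotient.
\end{proof}

\subsection{Tilting modules over the de Rham complex}
Let $\Omega=S_p\otimes\bigwedge V_p$ be the de Rham complex. Let $\Omega_n$ be its subcomplex of polynomial degree $n$, where both $v$ and $dv$ have degree one for $v\in V$. The complex $\Omega_n$ is acyclic if $p\nmid n$. The Cartier isomorphism \cite{Kat70} is a multiplicative isomorphism
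\begin{equation}\label{eq:cartier}
\Fr\big(\Sym^{j-i}V\otimes\textstyle\bigwedge^iV\big)\cong H^i(\Omega_{jp}),
\end{equation}
given on generators by $v\mapsto v^p$ and $dv\mapsto v^{p-1}dv$.

For a symmetric monoidal category $\mathcal C$, let $\mathcal C^{[J]}$ be the category of graded objects $Y=(Y_0,\dots,Y_J)$, with the tensor product truncated above degree $J$. An object $Z$ placed in degree $j$ is written $Z\langle j\rangle$. Then
\[
A=(\Omega_0,\Omega_p,\dots,\Omega_{Jp})
\]
is a commutative algebra in $D^b(G)^{[J]}$, and $A_0=k$. Free modules satisfy
\begin{equation}\label{eq:adj}
\Hom_A(A\otimes Z\langle j\rangle,Y[n])=\Hom(Z,Y_j[n]).
\end{equation}
Every $A$-module is a finite iterated cone of free modules, as one sees by starting in its lowest degree.

Let $\cM_p$ be the category of $A$-modules all of whose components lie in $\cD_p$. By \eqref{eq:cartier} it is a direct factor of the category of all $A$-modules. It is Hom-finite and idempotent complete, hence Krull--Schmidt.

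For $Y\in\cM_p$ we put
\[
N(Y)=\bigoplus_{j=0}^J\Hom(k,Y_j)=\bigoplus_{j=0}^J\Hom_A(A\langle j\rangle,Y).
\]
This is a graded $R'_p$-module, since \eqref{eq:cartier} identifies $\Hom(k,A_j)$ with the degree $j$ part of $R'_p$.

For an index $a=(\chi,j)$ with $\chi\in X$ and $0\leq j\leq J$, let $\sD(a)=A\otimes\Delta_\chi\langle j\rangle$. These objects generate $\cM_p$. We write $(\psi,i)\prec(\chi,j)$ if $i>j$, or if $i=j$ and $\psi<\chi$. This order has no infinite descending chains. By \eqref{eq:adj}, we have $\Hom^*(\sD(a),\sD(a))=k$, and $\Hom^*(\sD(b),\sD(a))=0$ unless $b\preceq a$.

\begin{Def}
An object of $\cM_p$ is \emph{tilting} if it is a direct summand of an object $Y$ with the following two properties.
\begin{enumerate}
\item $Y$ is an iterated extension of objects $\sD(a)[-n]$ with $n\geq0$.
\item $\Hom(\sD(a),Y[n])=0$ for all $a$ and all $n>0$.
\end{enumerate}
\end{Def}

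We construct a tilting object $\sT(a)$ for each $a=(\chi,j)$ by Ringel's procedure. Start with $Y=\sD(a)$, and treat the degrees $i=j,\dots,J$ in turn. In degree $i$, choose a finite subset of $X$ which is closed under predecessors and indexes all composition factors of the cohomology of $Y_i$. Run through its elements $\psi$ in decreasing order. For each $b=(\psi,i)$, replace $Y$ by the cone of the evaluation map
\begin{equation}\label{eq:ringel}
\bigoplus_{n>0}\Hom(\sD(b)[-n],Y)\otimes\sD(b)[-n]\longrightarrow Y.
\end{equation}
This step achieves (2) for the index $b$. It does not affect the indices treated before, and it preserves (1). The final object $\sT(a)$ is therefore tilting, and in the Grothendieck group
\begin{equation}\label{eq:triangular}
[\sT(a)]=[\sD(a)]+\sum_{b\prec a}e_p(a,b)\,[\sD(b)],
\end{equation}
with finitely many nonzero integers $e_p(a,b)$.

\begin{Prop}\label{prop:K0}
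There is a homomorphism $\Phi_p\colon K_0(\cM_p)\to\ZZ$ such that $\Phi_p[Y]=\phi_J(N(Y))$ for every tilting object $Y$.
\end{Prop}

\begin{proof}
By (1) and (2), we have $\Hom(Y,Y'[n])=0$ for tilting objects $Y,Y'$ and $n>0$. By induction on $\prec$, the objects $\sT(a)$ generate $\cM_p$. So the tilting objects form a silting subcategory. The Grothendieck group of a Krull--Schmidt triangulated category is free on the indecomposable objects of any silting subcategory \cite[Theorem 2.27]{AI12}. Since $\phi_J\circ N$ is additive on direct sums, the claim follows.
\end{proof}

We put $c_p(\chi,j)=\Phi_p[\sD(\chi,j)]$. These integers do not depend on any lattice $M$.

\subsection{Symmetric powers are tilting}
The projection $\Omega\to S_p$ is a map of differential graded algebras. For a $G$-lattice $M$ and $0\leq m<p$, it makes
\[
\big(\Sym^{m+jp}V_p\otimes M_p\big)_{0\leq j\leq J}
\]
into an $A$-module. Let $Y^{m}$ be its component in $\cM_p$. Then $\bigoplus_mN(Y^{m})$ is the truncation of \eqref{eq:push}.

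\begin{Theorem}\label{thm:symtilt}
If $p$ is large in terms of $M$, then $Y^{m}$ is tilting, and
\[
[Y^{m}]=\sum_{j=0}^J\sum_{\chi\in X}\big[\Sym^{m+jp}V\otimes M:\lambda_\chi\big]\,[\sD(\chi,j)].
\]
\end{Theorem}

\begin{proof}
Property (2) follows from \eqref{eq:adj}, because the components of $Y^m$ have good filtrations by Lemma \ref{lem:good}.

For (1), let $x_i$ be a basis of $V$, and let $\partial_i$ be the dual basis, acting on $DV=\bigoplus_nD^nV$. Give the $\Omega$-module $\Omega\otimes DV$ the $G$-equivariant differential
\[
\theta\otimes y\longmapsto d\theta\otimes y+(-1)^{|\theta|}\sum_i\theta\wedge dx_i\otimes\partial_iy .
\]
The projection $\Omega\otimes DV\to S_p$ is a quasi-isomorphism. Indeed, after filtering by the degree in $S_p$ only the second term of the differential remains. This is the dual of the Koszul differential, and its cohomology on $\bigwedge V\otimes DV$ is $k$.

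Now take the part of total polynomial degree congruent to $m$ modulo $p$, and filter it by the differential graded submodules $\Omega\otimes D^{\leq n}V$. The $n$-th quotient is acyclic unless $n=m+jp$ for some $j$, and in that case it is the free module $A\otimes D^nV\langle j\rangle$. Hence $Y^m$ is an iterated extension of the components in $\cM_p$ of the modules
\[
A\otimes\big(D^{m+jp}V_p\otimes M_p\big)\langle j\rangle,\qquad 0\leq j\leq J.
\]
By Lemma \ref{lem:good}, the representation in parentheses has a Weyl filtration. Its character is that of $\Sym^{m+jp}V\otimes M$. This proves (1) and the formula.
\end{proof}

Combining Lemma \ref{lem:trunc}, Proposition \ref{prop:K0} and Theorem \ref{thm:symtilt}, we obtain the following.

\begin{Cor}\label{cor:formula}
If $p$ is large in terms of $M$, then
\[
\phi(F_*\Cov(M)_p)=\sum_{j=0}^J\sum_{\chi\in X}c_p(\chi,j)\sum_{n=jp}^{(j+1)p-1}\big[\Sym^nV\otimes M:\lambda_\chi(p)\big].
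\]
\end{Cor}

\begin{Ex}
Let $G=\mathrm{SL}_2$, with $V$ the standard representation. The complex $A_1=\Omega_p$ is the fibre of the nonzero map $\Sym^pV\to D^pV$, whose kernel and cokernel are both $\Fr V$. The first nontrivial step \eqref{eq:ringel} in the construction of $\sT(0,0)$ cones off the map $D^pV[-1]\to A_1$. So the degree one component of $\sT(0,0)$ is $\Sym^pV$, as Theorem \ref{thm:symtilt} predicts.
\end{Ex}

\section{Independence of the characteristic}\label{sec:ind}

The aim of this section is the following result.

\begin{Theorem}\label{thm:indep}
For each index $a$, the integer $c_p(a)$ has the same value $c(a)$ for all large $p$.
\end{Theorem}

\subsection{The de Rham complex in degree $p$}
Put $C=\Omega_p$. By \eqref{eq:cartier} there is a triangle
\begin{equation}\label{eq:C}
\Fr V\longrightarrow C\longrightarrow\Fr V[-1]\xrightarrow{\ \kappa\ }\Fr V[1].
\end{equation}
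The class $\kappa$ is familiar from \cite{FS97}. We need its restriction to $B$, and for this we use two facts.

First, let $B_1$ be the Frobenius kernel of $B$. For large $p$ there is an isomorphism of $B$-algebras
\begin{equation}\label{eq:FP}
H^*(B_1,k)\cong\Fr\Sym(\n^*),
\end{equation}
with $\n^*$ in degree two \cite{AJ84,FP86}. It is induced by Hochschild's map, which is natural in the restricted Lie algebra. In particular, for $\xi\in\n$, restriction of degree two classes to the subalgebra $k[\xi]/(\xi^p)$ is evaluation at the Frobenius twist of $\xi$.

Second, for $\nu\in X$ the cohomology $H^*(B,\nu)$ is computed by a weight space of the normalized Hochschild complex of the unipotent radical. This is the base change of a finite complex of finite free $\ZZ$-modules. It vanishes unless $-\nu$ is a sum of positive roots, and it lies in degrees at most the height of $-\nu$. Consequently, the $\Ext$ groups between fixed $B$-lattices have the same dimensions for large $p$ as in characteristic zero.

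\begin{Lemma}\label{lem:eta}
\begin{enumerate}
\item For fixed $\chi,\psi\in X$, the total dimension of $\Ext^*_B(p\chi,p\psi)$ and the degrees in which it lies are bounded independently of $p$.
\item For large $p$ there is a morphism $\eta\colon\Fr\n^*[-2]\to k$ in $D^b(B)$ whose powers induce, for each $B$-lattice $U$, each $i$, and $p$ large in terms of these, an isomorphism
\[
\bigoplus_{b\geq0}\Ext_B^{i-2b}(U,\Sym^b\n^*)\longrightarrow\Ext^i_B(\Fr U,k).
\]
\item After possibly changing the sign of $\eta$, the restriction of $\kappa$ to $B$ is obtained by composing the twist of the action map $V\to V\otimes\n^*$ with $1\otimes\eta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{eq:FP}, the Hochschild--Serre spectral sequence for $B_1\subset B$ reads
\[
E_2^{a,2b}=\Ext^a_B(U,\Sym^b\n^*)\Longrightarrow\Ext_B^{a+2b}(\Fr U,k),
\]
and its odd rows vanish. The weights of $\Sym^b\n^*$ have height at least $b$. So (1) follows from the second fact above.

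For (2), take $U=\n^*$. The only obstruction to lifting the identity in $E_2^{0,2}$ lies in $H^3(B,\n)$. In characteristic zero this group is $H^3(G/B,\Omega^1_{G/B})^G=0$, so it vanishes for large $p$. Let $\eta$ be a lift. For $b<p$, its $b$-th power is a map $\Sym^b\n^*[-2b]\to R\Gamma(B_1,k)$ in the derived category of $B/B_1$. By \eqref{eq:FP} it induces an isomorphism on $H^{2b}$. The sum of these maps is thus an isomorphism in cohomological degrees less than $2p$, which gives (2).

For (3), note that $\Ext^2_B(V,V)=\Ext^2_G(V,V)=0$ for large $p$. So a class in $\Ext^2_B(\Fr V,\Fr V)$ is determined by its restriction to $B_1$, and hence by its restrictions to the algebras $k[\xi]/(\xi^p)$ with $\xi\in\n$.

Up to a universal sign, the periodic resolution computes this restriction of $\kappa$ as follows. Represent a class in $H^1(C)$ by a closed form, apply $\xi$, choose a primitive, and apply $\xi^{p-1}$. For the form $v^{p-1}dv$, Cartan's formula and Hochschild's identity give
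\[
\xi(v^{p-1}dv)=d(v^{p-1}\xi v),\qquad
\xi^{p-1}(v^{p-1}\xi v)=v^{p-1}\xi^pv-(\xi v)^p=-(\xi v)^p.
\]
So the restriction is, up to sign, the Frobenius twist of the endomorphism $\xi$ of $V$.
\end{proof}

\subsection{A model in characteristic zero}
Let $\omega$ be a nonprincipal ultrafilter on the set of maximal ideals of $\oo$, and let $K$ be the ultraproduct of the fields $k$. It is an algebraically closed extension of the fraction field of $\oo$, of the cardinality of the continuum.

We form the ultraproduct of the $\infty$-categories $D^b(B_p)$, that is, the filtered colimit of their products over the sets in $\omega$ (see \cite{BSS20}). It is again stable, idempotent complete and symmetric monoidal. Its Hom groups are the ultraproducts of the Hom groups, and cones are formed factor by factor. Let $\cP_\omega$ be its thick subcategory generated by the sequences $(p\chi)_p$, $\chi\in X$.

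A representation of $B_K$ is the ultraproduct of representations of the groups $B_p$ of bounded dimension and bounded weights. Taking their Frobenius twists defines an exact symmetric monoidal functor $\Fr\colon D^b(B_K)\to\cP_\omega$.

Let $E=\Sym(\n^*[-2])$ be the free commutative algebra on $\n^*[-2]$ in the ind-completion of $D^b(B_K)$. Let $\Perf(E)$ be the thick subcategory of $E$-modules generated by the modules $E\otimes\chi$. The action map defines a morphism $E\otimes V[-1]\to E\otimes V[1]$, and we denote its fibre by $C_K$.

\begin{Prop}\label{prop:model}
There is a symmetric monoidal equivalence $\Perf(E)\simeq\cP_\omega$ which sends $E\otimes U$ to $\Fr U$, naturally in $U$, and sends $E\otimes V\to C_K$ to the map $\Fr V\to C$. It identifies the free commutative algebra on $C_K\langle1\rangle$ in $\Perf(E)^{[J]}$ with $A$.
\end{Prop}

\begin{proof}
Since $E$ is free, the morphisms $\eta$ define a map of commutative algebras $\Fr E\to\one$ in the ind-completion of $\cP_\omega$. The functor $Y\mapsto\Fr Y\otimes_{\Fr E}\one$ is symmetric monoidal, and it sends $E\otimes U$ to $\Fr U$. On morphisms between shifts of the generators $E\otimes\chi$, it is the ultraproduct of the isomorphisms in Lemma \ref{lem:eta}(2). So it is fully faithful on $\Perf(E)$, with image $\cP_\omega$. The assertion on $C_K$ follows from \eqref{eq:C} and Lemma \ref{lem:eta}(3).

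Finally, the inclusion of $A_1=C$ induces an algebra map from the free commutative algebra on $C\langle1\rangle$ to $A$. In degree $j$ it is the multiplication map $\Sym^jC\to\Omega_{jp}$, where $\Sym^jC$ is a direct summand of $C^{\otimes j}$ because $j!$ is invertible. By \eqref{eq:cartier} this map is a quasi-isomorphism for $j\leq J<p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:indep}]
\emph{Step 1: passing to $B$.} The functor $\RInd_B^G$ is lax monoidal and satisfies the projection formula. It therefore sends $A$-modules in $\cP_p^{[J]}$ to objects of $\cM_p$, and it sends $A\otimes Z\langle j\rangle$ to $A\otimes\RInd_B^G(Z)\langle j\rangle$. Both categories are generated by free modules. By \eqref{eq:adj} and Theorem \ref{thm:induction}, this functor is an equivalence. We use it to identify the two categories.

\emph{Step 2: comparing two ultrafilters.} Let $\cM_\omega$ be the stable subcategory of the ultraproduct of the $\cM_p$ generated by the sequences
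\[
\mathsf F(\chi,j)=(A\otimes p\chi\langle j\rangle)_p.
\]
There is a natural functor from $\cM_\omega$ to the category of $A$-modules in $\cP_\omega^{[J]}$. By \eqref{eq:adj} it is fully faithful on the generators, and hence on all of $\cM_\omega$. So Proposition \ref{prop:model} describes $\cM_\omega$ purely in terms of $B$, $V$ and the field $K$. This description includes the objects $\mathsf F(\chi,j)$. It also includes the action of $R'\otimes K$ on
\[
N(Y)=\bigoplus_j\Hom(\mathsf F(0,j),Y),
\]
which is induced by the map $E\otimes V\to C_K$.

Let $\omega'$ be a second nonprincipal ultrafilter, with field $K'$. Choose an isomorphism $K\cong K'$ over the fraction field of $\oo$. We obtain an exact equivalence
\[
\Theta\colon\cM_\omega\longrightarrow\cM_{\omega'},
\]
which preserves each $\mathsf F(\chi,j)$ and commutes with $N$. The chosen isomorphism of fields respects $R$ and $I$, so $\phi_J(N(\Theta Y))=\phi_J(N(Y))$.

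\emph{Step 3: the tilting objects correspond.} Let $(Y_p)$ and $(Y'_p)$ be objects of $\cM_\omega$. By Lemma \ref{lem:eta}(1), on a set in $\omega$ the graded spaces $\Hom^*(Y_p,Y'_p)$ have bounded dimension and lie in bounded degrees. So cones of evaluation maps and fibres of coevaluation maps between such objects lie in $\cM_\omega$. They can be formed either factor by factor or intrinsically in $\cM_\omega$.

The functor $Z\mapsto A\otimes Z\langle j\rangle$ is fully faithful. Lemma \ref{lem:mutation} and induction on $\chi$ therefore show that the sequence $\sD(a)$ lies in $\cM_\omega$, and that $\Theta$ sends it to the sequence $\sD(a)$ in $\cM_{\omega'}$.

The components of an object of $\cM_\omega$ involve only a fixed finite set of weights $\lambda_\psi$, on a set in $\omega$. So the construction of $\sT(a)$ uses boundedly many steps \eqref{eq:ringel}. It follows that the sequence $\sT(a)$ lies in $\cM_\omega$ and is also preserved by $\Theta$.

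The integers $e_p(a,b)$ are alternating sums of the dimensions of the Hom spaces in these steps. Hence they have the same finite limit along $\omega$ and along $\omega'$, and only finitely many indices $b$ occur. The same holds for $\phi_J(N(\sT(a)))$. Indeed, the modules $N(\sT(a))$ have bounded dimension, and on such modules $\phi_J$ commutes with ultraproducts.

\emph{Step 4: conclusion.} By \eqref{eq:triangular} and Proposition \ref{prop:K0},
\[
c_p(a)=\phi_J(N(\sT(a)))-\sum_{b\prec a}e_p(a,b)\,c_p(b).
\]
By induction on $\prec$, the integers $c_p(a)$ have the same finite limit along $\omega$ and along $\omega'$. Since the two ultrafilters were arbitrary, $c_p(a)$ is eventually constant.
\end{proof}

\section{F-signature of reductive quotient singularities}\label{sec:main}

\subsection{The formula in terms of symmetric powers}
We keep the setting of \S\ref{sub:setting}.

\begin{Theorem}\label{thm:formula}
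There is a finite set $\Sigma\subset X$ such that, for every $G$-lattice $M$ and all $p$ which are large in terms of $M$,
\[
\phi(F_*\Cov(M)_p)=\sum_{j=0}^J\sum_{\chi\in\Sigma}c(\chi,j)\sum_{n=jp}^{(j+1)p-1}\big[\Sym^nV\otimes M:\lambda_\chi(p)\big].
\]
\end{Theorem}

\begin{proof}
For $n<(J+1)p$ and $p$ large in terms of $M$, the weights of $\Sym^nV\otimes M$ have norm at most a constant times $p$. The constant is independent of $M$. So only a fixed finite set of $\chi$ contributes in Corollary \ref{cor:formula}, and Theorem \ref{thm:indep} applies.
\end{proof}

\begin{proof}[Proof of Theorem B]
A connected reductive group over $\overline\QQ$ and its representations have split forms over $\ZZ$. Apply Theorem \ref{thm:formula} with $R=R'\otimes\oo$ and trivial $M$.
\end{proof}

\subsection{Convergence}
The right-hand side of Theorem \ref{thm:formula} is eventually a quasi-polynomial in $p$. It remains to show that its coefficient of $p^d$ does not depend on the residue class of $p$. For this we let $M$ vary.

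We use the structure theorem for vector partition functions \cite{DM88,SV03}. Let $a_0,\dots,a_t$ be vectors in a free abelian group $\Lambda$ which span $\Lambda_{\mathbb R}$ and lie in an open half-space. Let $P(b)$ be the number of ways to write $b$ as a non-negative integer combination of them. Then there is a finite arrangement of linear hyperplanes such that, on each of its open chambers,
\begin{equation}\label{eq:vpf}
P(b)=\sum_g g(b)\,Q_g(b).
\end{equation}
Here the $Q_g$ are polynomials which depend on the chamber. The sum is over the finitely many characters $g\colon\Lambda\to\mathbb C^*$ for which the vectors $a_i$ with $g(a_i)=1$ span $\Lambda_{\mathbb R}$. All these characters have finite order.

\begin{Prop}\label{prop:limit}
Assume that, in characteristic zero, the general orbit of $G$ in $\Spec S$ is closed and has trivial stabilizer. Then $\phi(F_*R'_p)=Lp^d+O(p^{d-1})$ for a rational number $L$.
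\end{Prop}

\begin{proof}
Let $\nu_1,\dots,\nu_t$ be the weights of $V$, with multiplicities. They span $X_{\mathbb R}$, since the action is faithful. Let $P(n,\nu)$ be the dimension of the weight space of weight $\nu$ in $\Sym^{\leq n}V$. This is the partition function of the vectors $(1,0),(1,\nu_1),\dots,(1,\nu_t)$ in $\ZZ\times X$. Each of these vectors has first coordinate $1$. Therefore:
\begin{equation}\label{eq:trivial}
\text{the only character $g$ in \eqref{eq:vpf} which is trivial on $0\times X$ is $g=1$.}
\end{equation}

Weyl's formula states that $[Z:\lambda]=\sum_{u\in W}(-1)^{\ell(u)}\dim Z_{\lambda+\rho-u\rho}$. With it, Theorem \ref{thm:formula} takes the form
\[
\phi(F_*\Cov(M)_p)=\sum_{\mu\in X}\dim M_\mu\cdot H(p,\mu).
\]
Here $H(p,\mu)$ is a fixed finite rational linear combination of terms
\begin{equation}\label{eq:terms}
P(jp-1,\ p\psi+\nu-v\mu),\qquad j\geq1,\quad \psi,\nu\in X,\quad v\in W.
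\end{equation}
We have averaged over $v$, so that $H(p,\mu)$ is $W$-invariant in $\mu$. Note that $H(p,0)=\phi(F_*R'_p)=O(p^d)$.

By our assumption the quotient map is generically a $G$-torsor \cite{Lun73}. So $\Cov(M)$ has rank $\dim M$ over $R'$, and Lemma \ref{lem:uniform} gives
\[
\phi(F_*\Cov(M)_p)=\dim M\cdot H(p,0)+O(p^{d-1}).
\]
Every $W$-orbit sum in $\ZZ[X]$ is an integer combination of characters of lattices. Hence, for each fixed $\mu\in X$,
\begin{equation}\label{eq:flat}
H(p,\mu)=H(p,0)+O(p^{d-1}).
\end{equation}

Next we locate the arguments in \eqref{eq:terms} with respect to the chambers. Let $l$ be a linear form defining a hyperplane of the arrangement. If $l(j,\psi)\neq0$, then for large $p$ the sign of $l$ on the argument is that of $l(j,\psi)$. If $l(j,\psi)=0$, then the value of $l$ is $l(-1,\nu)-l(0,v\mu)$. This is a nonconstant affine function of $\mu$, because $j\neq0$. So there is a translate $\mathcal K$ of an open cone in $X_{\mathbb R}$ such that, for $\mu\in\mathcal K\cap X$ and $p$ large in terms of $\mu$, each argument lies in a fixed open chamber. By \eqref{eq:vpf} and \eqref{eq:trivial}, in this range
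\[
H(p,\mu)=Q(p,\mu)+\sum_{\sigma\neq1}\sigma(\mu)\,Q_\sigma(p,\mu).
\]
Here $Q$ is a polynomial, and $\sigma$ runs over finitely many nontrivial characters of $X$ of finite order. Each $Q_\sigma$ is a polynomial in $p$ and $\mu$ whose coefficients are periodic in $p$.

Fix a residue class $r$ modulo the common period which contains infinitely many primes. On this class, $H(p,\mu)$ is eventually a polynomial in $p$ for each $\mu\in\mathcal K\cap X$. It takes rational values, so it has rational coefficients. By \eqref{eq:flat} its degree is at most $d$, and its coefficient $L_r$ of $p^d$ is independent of $\mu$.

The set $\mathcal K$ meets every coset of every finite index subgroup of $X$ in a Zariski dense set. So distinct characters of finite order are linearly independent over polynomials on $\mathcal K\cap X$. It follows that $L_r$ is the coefficient of $p^d$ in $Q$, which does not depend on $r$. Now \eqref{eq:flat} proves the proposition.
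\end{proof}

\begin{proof}[Proof of Theorem A]
We may assume that $R$ has positive dimension. Let $Z=\Spec\Sym(V)$, and let $G_0$ be the stabilizer of a point on a general closed orbit in $Z$. The group $\Gamma=N_G(G_0)/G_0$ is reductive and acts linearly on $Z^{G_0}$. By the theorem of Luna and Richardson \cite{LR79}, restriction of functions is a graded isomorphism
\[
R\cong\overline\QQ[Z^{G_0}]^{\Gamma},
\]
and the general $\Gamma$-orbit in $Z^{G_0}$ is closed with trivial stabilizer. The same is then true for the identity component $\Gamma^\circ$.

The ring $R'=\overline\QQ[Z^{G_0}]^{\Gamma^\circ}$ is finite over $R$, of rank $r$ say. After choosing a split form of $\Gamma^\circ$ and models of $R$ and $I$, we are in the setting of \S\ref{sub:setting}. Any two models agree at all but finitely many primes of a common number field. By Lemma \ref{lem:uniform} and Proposition \ref{prop:limit},
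\[
\phi^\infty(R_p)=\frac{\phi(F_*R'_p)}{r\,p^d}+O(1/p)=\frac Lr+O(1/p).
\]
The two choices of $\phi$ give the two assertions.
\end{proof}

\begin{Cor}\label{cor:luna}
Let a complex reductive group $G$ act on a smooth affine variety $Y$, and let $y$ be a closed point of $Y/\!\!/G$. Choose a model over a finitely generated $\ZZ$-algebra. There is a positive rational number $s_\infty$ such that, at all closed points of a dense open subset of the base, the F-signature of the reduction of $Y/\!\!/G$ at $y$ is $s_\infty+O(1/p)$, where $p$ is the residue characteristic.
\end{Cor}

\begin{proof}
By Luna's slice theorem \cite{Lun73}, the pointed variety $(Y/\!\!/G,y)$ has a common \'etale neighbourhood with the vertex of the quotient of a representation by a reductive stabilizer. This group and its representation are defined over $\overline\QQ$. The \'etale neighbourhood spreads out, and the F-signature is unchanged by completion and by extension of a perfect residue field \cite{Yao06}. So Theorem A applies, and positivity follows from \cite{TY25}.
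\end{proof}

The integers $c(\chi,j)$ are produced by the finite procedure \eqref{eq:ringel}, which can be carried out in the characteristic zero model of Proposition \ref{prop:model}. For tilting modules of $G$ alone, the analogous numbers are values of Kazhdan--Lusztig polynomials. This suggests the following question.

\begin{Que}
Is there a Kazhdan--Lusztig type recursion, depending only on the root datum of $G$ and the weights of $V$, which computes the integers $e_p(a,b)$ for large $p$?
\end{Que}

\begin{thebibliography}{HMPT26}

\bibitem[AA26]{AA26} R. Ajit, D. Apsley, \emph{Uniform positivity of the F-signature and pure descent of klt singularities}, arXiv:2611.26163.

\bibitem[ABG04]{ABG04} S. Arkhipov, R. Bezrukavnikov, V. Ginzburg, \emph{Quantum groups, the loop Grassmannian, and the Springer resolution}, J. Amer. Math. Soc. 17 (2004).

\bibitem[AI12]{AI12} T. Aihara, O. Iyama, \emph{Silting mutation in triangulated categories}, J. Lond. Math. Soc. 85 (2012).

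\bibitem[AJ84]{AJ84} H. H. Andersen, J. C. Jantzen, \emph{Cohomology of induced representations for algebraic groups}, Math. Ann. 269 (1984).

\bibitem[AJS94]{AJS94} H. H. Andersen, J. C. Jantzen, W. Soergel, \emph{Representations of quantum groups at a $p$-th root of unity and of semisimple groups in characteristic $p$: independence of $p$}, Ast\'erisque 220 (1994).

\bibitem[AR18]{AR18} P. Achar, S. Riche, \emph{Reductive groups, the loop Grassmannian, and the Springer resolution}, Invent. Math. 214 (2018).

\bibitem[BC16]{BC16} H. Brenner, A. Caminata, \emph{The symmetric signature}, arXiv:1602.07184.

\bibitem[BC17]{BC17} H. Brenner, A. Caminata, \emph{Differential symmetric signature in high dimension}, arXiv:1711.07239.

\bibitem[BM13]{BM13} R. Bezrukavnikov, I. Mirkovi\'c, \emph{Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution}, Ann. of Math. 178 (2013).

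\bibitem[BSS20]{BSS20} T. Barthel, T. Schlank, N. Stapleton, \emph{Chromatic homotopy theory is asymptotically algebraic}, Invent. Math. 220 (2020).

\bibitem[CR26]{CR26} J. Castillo-Rey, \emph{Limit F-invariants of the simple singularities and the Fermat hypersurfaces}, arXiv:2609.39133.

\bibitem[CSTZ24]{CSTZ24} A. Caminata, S. Shideler, K. Tucker, F. Zerman, \emph{F-signature functions of diagonal hypersurfaces}, preprint (2024).

\bibitem[DI87]{DI87} P. Deligne, L. Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987).

\bibitem[DM88]{DM88} W. Dahmen, C. Micchelli, \emph{The number of solutions to linear Diophantine equations and multivariate splines}, Trans. Amer. Math. Soc. 308 (1988).

\bibitem[FP86]{FP86} E. Friedlander, B. Parshall, \emph{Cohomology of Lie algebras and algebraic groups}, Amer. J. Math. 108 (1986).

\bibitem[FS97]{FS97} E. Friedlander, A. Suslin, \emph{Cohomology of finite group schemes over a field}, Invent. Math. 127 (1997).

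\bibitem[GM10]{GM10} I. Gessel, P. Monsky, \emph{The limit as $p\to\infty$ of the Hilbert--Kunz multiplicity of $\sum x_i^{d_i}$}, preprint (2010).

\bibitem[HKS16]{HKS16} T. Hodge, P. Karuppuchamy, L. Scott, \emph{Remarks on the ABG induction theorem}, preprint (2016).

\bibitem[HL02]{HL02} C. Huneke, G. Leuschke, \emph{Two theorems about maximal Cohen--Macaulay modules}, Math. Ann. 324 (2002).

\bibitem[HMPT26]{HMPT26} H. Huang, C. Meng, S. Pande, Y. Tarasova, \emph{The F-signature of determinantal rings}, arXiv:2609.32955.

\bibitem[Jan03]{Jan03} J. C. Jantzen, \emph{Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.

\bibitem[Kat70]{Kat70} N. Katz, \emph{Nilpotent connections and the monodromy theorem}, Publ. Math. IH\'ES 39 (1970).

\bibitem[LP26]{LP26} H. Luo, T. Polstra, \emph{Uniform bounds of F-signature and effective ideal containments}, arXiv:2611.25974.

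\bibitem[LR79]{LR79} D. Luna, R. W. Richardson, \emph{A generalization of the Chevalley restriction theorem}, Duke Math. J. 46 (1979).

\bibitem[Lun73]{Lun73} D. Luna, \emph{Slices \'etales}, Bull. Soc. Math. France, M\'emoire 33 (1973).

\bibitem[Lur17]{Lur17} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem[Lyl26]{Lyl26} J. Lyle, \emph{Frobenius multiplicities and F-signatures of Grassmannians of two-planes}, arXiv:2610.00362.

\bibitem[PT18]{PT18} T. Polstra, K. Tucker, \emph{F-signature and Hilbert--Kunz multiplicity: a combined approach and comparison}, Algebra Number Theory 12 (2018).

\bibitem[Rin91]{Rin91} C. M. Ringel, \emph{The category of modules with good filtrations over a quasi-hereditary algebra has almost split sequences}, Math. Z. 208 (1991).

\bibitem[RSV19]{RSV19} T. Raedschelders, \v S. \v Spenko, M. Van den Bergh, \emph{The Frobenius morphism in invariant theory}, Adv. Math. 348 (2019).

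\bibitem[Ses77]{Ses77} C. S. Seshadri, \emph{Geometric reductivity over arbitrary base}, Adv. Math. 26 (1977).

\bibitem[Sin05]{Sin05} A. K. Singh, \emph{The F-signature of an affine semigroup ring}, J. Pure Appl. Algebra 196 (2005).

\bibitem[Smi20]{Smi20} I. Smirnov, \emph{On semicontinuity of multiplicities in families}, Doc. Math. 25 (2020).

\bibitem[SV03]{SV03} A. Szenes, M. Vergne, \emph{Residue formulae for vector partitions and Euler--MacLaurin sums}, Adv. in Appl. Math. 30 (2003).

\bibitem[Tuc12]{Tuc12} K. Tucker, \emph{F-signature exists}, Invent. Math. 190 (2012).

\bibitem[TY25]{TY25} S. Takagi, T. Yamaguchi, \emph{On the uniform positivity of F-signature under reduction modulo $p$}, arXiv:2507.16566.

\bibitem[WY04]{WY04} K.-i. Watanabe, K.-i. Yoshida, \emph{Minimal relative Hilbert--Kunz multiplicity}, Illinois J. Math. 48 (2004).

\bibitem[Yao06]{Yao06} Y. Yao, \emph{Observations on the F-signature of local rings of characteristic $p$}, J. Algebra 299 (2006).

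\end{thebibliography}

\end{document}
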